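\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\R{\mathbb{R}}
\def\curl{\mathrm{curl}\,}
\def\supp{\mathrm{supp}\,}
\def\u{\mathbf{u}}
\def\v{\mathbf{v}}
\def\w{\mathbf{w}}
\def\f{\mathbf{f}}
\def\K{\mathbf{K}}
\def\V{\mathbf{V}}
\def\J{\mathcal{J}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Yudovich's theorem in convex domains]{The boundary regularity threshold for Yudovich's theorem in planar convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Euler system with bounded vorticity and Lipschitz forcing on a bounded convex planar domain. We show that the critical modulus of continuity of the boundary tangent, for uniqueness of solutions, is
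$a/(\log\frac1r\,\log\log\frac1r)$.
For small $a$, solutions are unique for all data, and corners of aperture at most $\pi/2$ are allowed. For large $a$, there is a strictly convex $C^1$ domain in which an arbitrarily small force generates two different solutions from rest. Both statements follow from criteria on the curvature measure of a general convex domain.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded convex open set, scaled to have diameter $1$. An ideal incompressible fluid filling $\Omega$ obeys
\begin{equation}\label{P}\tag{P}
\begin{cases}
\partial_t\u+(\u\cdot\nabla)\u+\nabla\pi=\f,\qquad \nabla\cdot\u=0 &\text{in }\Omega\times(0,T),\\
\u\cdot\mathbf n=0&\text{on }\partial\Omega\times(0,T),\\
\u(\cdot,0)=\u_0&\text{in }\Omega.
\end{cases}
\end{equation}
We take $\curl\u_0\in L^\infty(\Omega)$ and $\f\in L^\infty(0,T;W^{1,\infty}(\Omega))$. In a smooth domain, such data determine exactly one solution with bounded vorticity, by the theorem of Yudovich \cite{Y}. Solutions exist in every convex domain \cite{T,BDT}. Bardos, Di Plinio and Temam \cite[Theorem 5.2]{BDT} proved uniqueness, for this class of data, in a rectangle and in domains with corners of aperture $\pi/m$. We ask in which convex domains their uniqueness theorem is true.

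Arbitrary apertures up to $\pi/2$ were treated by Lacave, Miot and Wang \cite{LMW} and, for $C^{1,1}$ sides which are straight near the corners, by Di Plinio and Temam \cite{DT}. In rougher domains the velocity need not be log-Lipschitz. Uniqueness is then known if the vorticity is constant near the boundary \cite{La,LZ,HZ}, or satisfies sign and support conditions \cite{AN1}. The work closest to ours is that of Agrawal and Nahmod \cite{AN2}. They prove uniqueness for all bounded vorticities, with $\f=0$, in a class of domains which includes the convex $C^{1,\alpha}$ domains, $\alpha>0$. Their hypotheses require a bi-Lipschitz Riemann map, and so exclude corners.

Our answer is in terms of the curvature measure $\kappa$ of $\partial\Omega$, which assigns to an arc the angle through which the tangent turns along it. Let $\Sigma$ be the set of corners of aperture at most $\pi/2$; there are at most four. Let $\kappa^\circ$ be the restriction of $\kappa$ to $\partial\Omega\setminus\Sigma$, and put
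$$
m(x;r,R)=\int_r^R\kappa^\circ\big(B(x,s)\big)\frac{\d s}{s},\qquad m(r)=\sup_{x\in\partial\Omega}m(x;r,1).
$$
If the sides of $\Omega$ have Dini continuous tangent, $m$ is bounded. If $\Omega$ has an obtuse corner, $m$ grows like $\log\frac1r$. We show that the dividing rate is
$$\log\log\log\tfrac1r .$$
Theorem \ref{thmU} gives uniqueness when $m$ stays below a small multiple of this rate. Theorem \ref{thmN} gives nonuniqueness when a slightly truncated version of $m$ stays above a large multiple of it. Corollary \ref{cor} translates this into the critical modulus of the abstract. In particular, uniqueness can fail in a convex domain with no corner at all. Our counterexamples use the force; Section \ref{s6} lists what we do not settle.

The uniqueness proof uses the tangential coordinate introduced in \cite{AN2}. We localize it, use it to bound the gradient of a regularized flow, and conclude by duality.

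The counterexample starts from the remark that a small disc sliding along a rough convex boundary is deformed, at the threshold by a power of $\log\log\frac1r$. Sliding it back and forth across a very short distance switches this deformation on and off almost instantly. We place many nested vortex layers in the disc, so that the successive deformations compound instead of cancelling. This lets us run a horseshoe map at the center faster than the log-Lipschitz estimate permits, and the horseshoe amplifies the difference between two solutions.

Several ingredients are borrowed. Nested layers produce logarithmic strain as in \cite{BC,KS}. Absorbing the errors of a layered flow into the force is the method of C\'ordoba and Mart\'inez-Zoroa \cite{CM}. The horseshoe is Smale's, and the link between particle stretching and linear growth is classical \cite{FV}. Vishik \cite{V} derived nonuniqueness from instability for forced flows with unbounded vorticity. A cascade of amplifiers followed by a compactness argument is used by Choi \cite{C}, also for unbounded vorticity.

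\subsection*{Plan of the paper.} Section \ref{s2} relates the curvature of $\partial\Omega$ to the deformation of fluid elements. Section \ref{s3} constructs the nested layers in the plane. In Section \ref{s4} we insert them in $\Omega$ and prove the amplification result. The main theorems are stated and proved in Section \ref{s5}, and Section \ref{s6} contains further remarks.

\subsection*{Notation.} We identify $\R^2$ with $\mathbb C$ and write $\nabla^\perp=(-\partial_2,\partial_1)$. The planar Biot--Savart kernel is $K(x)=x^\perp/(2\pi|x|^2)$, and $\K_\Omega=\nabla^\perp\Delta^{-1}$ with Dirichlet conditions. Constants written $C_\Omega$ depend only on a lower bound for the inradius of $\Omega$. Throughout, $L$ is a large parameter and
$$\ell=\log L,\qquad M=\ell^{40},\qquad \tau=L^{-1}\ell^{-5}.$$
No constant depends on $L$. The symbols $o(1)$ and $O(L^{-\infty})$ refer to $L\to\infty$.

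\section{Deformation estimates in a bounded convex domain}\label{s2}

\subsection{The Riemann map}
Let $\Psi$ map the unit disc conformally onto $\Omega$, with $\Psi(0)$ the center of a largest inscribed disc, and let $J=|\Psi'|^2$. We call $d(x)=1-|\Psi^{-1}(x)|$ the \emph{height} of $x$. We pull $\kappa$ back to the circle without changing notation. The facts on conformal maps used below are in \cite{Pom}. The Schwarz--Christoffel formula reads
\begin{equation}\label{SC}
\log J(\zeta)=\mathrm{const}+\frac2\pi\int\log\frac1{|\e^{it}-\zeta|}\,\d\kappa(t).
\end{equation}
Thus $J=J_cJ_0$, where $J_c=\prod_j|\zeta-\zeta_j|^{-\gamma_j}$, with $1\le\gamma_j<2$, accounts for $\Sigma$. Writing $I(\theta,t)$ for the arc of center $\e^{i\theta}$ and half-length $t$, we have
\begin{equation}\label{J0}
\log J_0\big((1-r)\e^{i\theta}\big)=\frac2\pi\int_r^1\kappa^\circ(I(\theta,t))\frac{\d t}t+O(1).
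\end{equation}
In particular $J_0\gtrsim1$.

Since $\Omega$ is a quasidisc, the boundary map is quasisymmetric. So, if $x=\Psi(\e^{i\theta})$ and $s(t)=\mathrm{diam}\,\Psi(I(\theta,t))$, then for $t<t'\le1$
$$
C_\Omega^{-1}(t'/t)^{1/C_\Omega}\le s(t')/s(t)\le C_\Omega(t'/t)^{C_\Omega},
$$
and $\Psi(I(\theta,t))\supset\partial\Omega\cap B(x,s(t)/C_\Omega)$. Split the integrals at a geometric sequence of values of $t$ with a large fixed ratio. The integrands being monotone and bounded, we find that
\begin{equation}\label{qs}
\int_{t_1}^{t_2}\kappa^\circ(I(\theta,t))\frac{\d t}t\quad\text{and}\quad m\big(x;s(t_1),s(t_2)\big)
\end{equation}
bound each other, up to a factor $C_\Omega$ and an additive constant. Consequently
\begin{equation}\label{calJ}
\J(L):=1+\sup_{|\zeta|\le1-\e^{-L}}J_0\lesssim\exp\big(C_\Omega\, m(\e^{-C_\Omega L})\big).
\end{equation}
We also recall from \cite{F} that, by convexity, $\K_\Omega$ maps $L^2$ into $H^1$ and $L^\infty$ into $L^\infty$.

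\subsection{An upper bound for the deformation}
Let $\Omega_L=\{d>\e^{-L}\}$. As $\Psi$ is H\"older continuous, $|\Omega\setminus\Omega_L|$ decays exponentially in $L$. For some $c_0>0$ we therefore have
\begin{equation}\label{sub}
\|\K_\Omega\omega-\mathbf 1_{\Omega_L}\K_{\Omega_L}\omega\|_{L^2(\Omega)}\lesssim\e^{-c_0L}\|\omega\|_\infty .
\end{equation}
Indeed, the difference of the two stream functions is harmonic in $\Omega_L$. Its energy is at most that of the Lipschitz function $\Delta^{-1}\omega$, cut off to the layer $\{d\le2\e^{-L}\}$. We may assume $c_0\le1$.

\begin{proposition}\label{flow}
Let $\omega\in L^\infty(\Omega\times(0,T))$ and $\J=\J(L)$. There is a spatially Lipschitz divergence free field $\v$ on $\Omega_L$, tangent to the boundary, such that $\|\K_\Omega\omega-\v\|_{L^2(\Omega_L)}\lesssim\e^{-c_0L}$ at each time, and whose flow $Y$ satisfies
$$|DY(t,s)|\lesssim\J^3\exp\big(CL\J^5|t-s|\big).$$
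The constants depend on $\Omega$ and $\|\omega\|_\infty$ only.
\end{proposition}

\begin{proof}
We work in the disc $|\zeta|<1-\e^{-L}$. Let $\psi$ vanish on its boundary, with $\Delta\psi$ equal to the mollification of $J\,\omega\circ\Psi$ at scale $\e^{-4L}$. Let $\v$ have stream function $\psi\circ\Psi^{-1}$. Since $J\lesssim d^{-2}$, the mollification costs $O(\e^{-2L})$ in $H^{-1}$, and \eqref{sub} gives the first claim. The trajectories of $\v$ solve $\dot\zeta=J^{-1}\nabla^\perp\psi$.

Put $q(\zeta)=\min(1,\min_j|\zeta-\zeta_j|)$. Then
\begin{equation}\label{ell}
|\nabla\psi|\lesssim L\J qJ_c,\qquad |D^2\psi|\lesssim L\J J_c .
\end{equation}
To see this at a point $\zeta$, split the source smoothly at distance $q(\zeta)/2$. The near part is $O(\J J_c(\zeta))$ and has gradient $O(\e^{CL})$, so the usual logarithmic estimate in a disc applies. For the far part, the $j$-th derivatives of the Green function are $O(|\zeta-\zeta'|^{-j})$. We integrate this bound against $\J J_c$, using $1\le\gamma_j<2$.

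Cover the disc, with bounded overlap, by discs of center $a_i$ and radius $q(a_i)/100$. Let $\chi_i$ be a subordinate partition of unity with $|\nabla\chi_i|\lesssim1/q$. We choose a chart $\Xi_i$ on each disc. If the distance from $a_i$ to the circle $|\zeta|=1-\e^{-L}$ exceeds $q(a_i)/10$, we take $\Xi_i=\zeta$. Otherwise, with $\zeta=\rho\e^{i\theta}$, we take
$$
\Xi_i=(p_i,\rho),\qquad p_i=\frac1{J_c(a_i)}\int_{\arg a_i}^\theta\rho J(\rho\e^{i\theta'})\,\d\theta' .
$$
We claim that for all vectors $\xi$, with a dot denoting the derivative along the flow,
\begin{equation}\label{chart}
\J^{-1}|\xi|\lesssim|D\Xi_i\,\xi|\lesssim\J|\xi|,\qquad|D\dot\Xi_i|\lesssim L\J^2 .
\end{equation}
For charts of the first kind this follows from \eqref{ell} and Koebe's bound $|\nabla\log J|\lesssim1/d$.

For the second kind we use convexity. We have $\rho\,\partial_\rho\log J=2(P-1)$, where $P=\mathrm{Re}(1+\zeta\Psi''/\Psi')$ is positive and harmonic, with mean $1$ on circles. Hence $|\partial_\rho J|+d|\partial_\rho^2J|\lesssim J(1+P)$, and
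$$
1\lesssim\partial_\theta p_i\lesssim\J,\qquad|\partial_\rho p_i|+d\,|\nabla\partial_\rho p_i|\lesssim\J .
$$
The equations of motion become
$$
\dot\rho=-\frac{\psi_\theta}{\rho J},\qquad\dot p_i=\frac{\psi_\rho}{J_c(a_i)}+\dot\rho\,\partial_\rho p_i .
$$
As $\psi_\theta$ vanishes on the boundary, \eqref{ell} gives $|\dot\rho|\lesssim L\J d$ and $|\nabla\dot\rho|\lesssim L\J$. This proves \eqref{chart}.

Let now $\xi$ be carried by the linearized flow, and set $g=J_c\sum_i\chi_i|D\Xi_i\xi|^2$. By \eqref{ell}, $\chi_i$ and $\log J_c$ vary at rate $O(L\J)$. So \eqref{chart} yields $|\dot g|\lesssim L\J^5g$. Finally, the ratio of $g$ to the squared physical length $J|\xi|^2$ lies between $c\J^{-3}$ and $C\J^2$.
\end{proof}

\subsection{A lower bound for the deformation}
Set $r^\sharp=\exp(-(\log\log\frac1r)^2)$. We shall use the following hypothesis, with a sufficiently large constant $C_\Omega$:
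\begin{equation}\label{H}\tag{H}
\liminf_{r\to0}\ \sup_{x\in\Lambda}\frac{m(x;r,r^\sharp)}{\log\log\log\frac1r}>C_\Omega\quad\text{for some compact }\Lambda\subset\partial\Omega\setminus\Sigma .
\end{equation}
Fix a smooth $\omega_V$ of integral $2\pi$, such that $J\,\omega_V\circ\Psi$ is radial and supported in $|\zeta|\le\frac14$. Outside that set, the stream function of $\V=\K_\Omega\omega_V$ is $\log|\zeta|$. There the flow $\Phi_\sigma$ of $\V$ preserves the height.

\begin{lemma}\label{sweep}
Assume \eqref{H}. For large $L$ there is a disc $B_L$ of radius $\e^{-2L}$, centered at height $\e^{-L}$, with the following property. For each $x_0\in2B_L$ there is $\sigma_1=O(L^{-\infty})$ such that $A_\sigma=D\Phi_\sigma(x_0)$ satisfies $\|A_{\sigma_1}\|=M$, and $\|A_\sigma\|\le M$ for $\sigma$ between $0$ and $\sigma_1$.
\end{lemma}

\begin{proof}
Apply \eqref{H} with $r=\e^{-cL}$, $c$ small, and use \eqref{qs}. We get $\theta$, with $\Psi(\e^{i\theta})\in\Lambda$, such that
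$$\frac2\pi\int_{\e^{-L}}^{\beta}\kappa^\circ(I(\theta,t))\frac{\d t}t\ge81\log\ell,\qquad\beta=\e^{-c\ell^2}.$$
Center $B_L$ at $\Psi((1-\e^{-L})\e^{i\theta})$ and let $\zeta_0=\Psi^{-1}(x_0)$. Consider the arc $|\zeta|=|\zeta_0|$, $|\arg\zeta-\theta|\le\beta$. By \eqref{SC}, the mean of $\log J$ on it is at most $\frac2\pi\int_\beta^1\kappa^\circ(I(\theta,t))\frac{\d t}t+O(1)$. Comparing with \eqref{J0}, we find a point of the arc where $J\le M^{-2}J(\zeta_0)$.

Now $|\V|=|\zeta|^{-1}J^{-1/2}$ and $A_\sigma\V(x_0)=\V(\Phi_\sigma x_0)$. So $\|A_\sigma\|\ge M$ when the trajectory reaches that point, and we stop it the first time the norm equals $M$. The travel time is at most $\int J\,\d\theta$ over the arc. Near $\Lambda$, short arcs have $\kappa$-measure uniformly less than $\pi/2$. By \eqref{SC} and Jensen's inequality, $J$ is therefore bounded in $L^p(\d\theta)$ there, for some $p>1$. The travel time is thus $O(\beta^{1-1/p})=O(L^{-\infty})$.
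\end{proof}

\section{Nested vortex layers in the plane}\label{s3}

Suppose that the point with coordinates $y$ has physical position $By$, where $B\in SL_2(\R)$. In these coordinates, a vorticity $\varpi(y)$ induces the velocity $K_B*\varpi$, with $K_B(y)=B^{-1}K(By)$. If $\varpi$ is even and vanishes near $0$, this velocity vanishes at $0$. Its gradient there,
$$S(\varpi,B)=\nabla(K_B*\varpi)(0),$$
lies in the plane $\mathfrak p_B$ of traceless matrices $X$ such that $BXB^{-1}$ is symmetric.

These objects depend only on the point $z(B)=Be_2/Be_1$ of the upper half plane, the quotient being taken in $\mathbb C$. By the distance of two matrices we mean the hyperbolic distance of these points. Distinct points give distinct planes $\mathfrak p_B$, and two such planes span the traceless matrices.

Consider profiles $\varpi_1,\varpi_2,\dots$ at rapidly decreasing scales, the $s$-th one being deformed by $A(t)F_s(t)$, where $A(t)$ is imposed from outside. Each layer follows the linear flow induced by the larger ones if
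\begin{equation}\label{nest}
\dot F_sF_s^{-1}=\sum_{s'<s}F_{s'}\,S(\varpi_{s'},AF_{s'})\,F_{s'}^{-1}.
\end{equation}
Equivalently, $F_1$ is constant and $F_{s+1}=F_sW_s$, with $\dot W_s=S(\varpi_s,AF_s)W_s$. We shall take $A$ periodic and piecewise constant, and call its intervals of constancy \emph{slots}.

\subsection{The profiles}
\begin{lemma}\label{prof}
There is a finite dimensional space $\mathcal P$ of smooth even functions, supported in $1\le|y|\le2$, with the following properties.
\begin{itemize}
\item[(i)] If $I,B',B''$ have mutual distances in $[\frac12,4]$, the three values of $S(\varpi,\cdot)$ can be prescribed in $\mathfrak p_I\times\mathfrak p_{B'}\times\mathfrak p_{B''}$ by a uniformly bounded linear choice of $\varpi\in\mathcal P$.
\item[(ii)] If $|z(B)|\le\ell^{-10}$ and $\|B\|\le L^{10}$, then $S(\varpi,B)=O(L^{-\infty})\|\varpi\|$.
\end{itemize}
\end{lemma}

\begin{proof}
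Fix a bump $\chi\ge0$ in $(1,2)$. Take $\varpi=\chi(|y|)\,\mathrm{Re}\,\Theta(-y_1/y_2)$, where
$$\Theta(z)=\exp\big(-\sqrt{1+i/z}\,\big)\,p\Big(\frac{z-i}{z+i}\Big),\qquad p\text{ a polynomial},\ \deg p\le5 .$$
The function $\Theta$ is holomorphic in the half plane and smooth up to the extended real line. The symmetric matrix $BS(\varpi,B)B^{-1}$ corresponds, by a fixed real linear isomorphism, to the complex number
$$
\int\frac{\varpi(y)\,\d y}{(By)^2}=\frac{c}{(Be_1)^2}\int_\R\frac{\mathrm{Re}\,\Theta(t)\,\d t}{(t-z(B))^2}=\frac{c\pi i\,\Theta'(z(B))}{(Be_1)^2}.
$$
Hermite interpolation gives (i). For (ii), note that $|Be_1|^{-2}=\mathrm{Im}\,z(B)$, and that $|\Theta'(z)|\lesssim\exp(-c|z|^{-1/2})\|\varpi\|$.
\end{proof}

Rotating $\mathcal P$ by a right angle gives the same lemma with $|z(B)|\ge\ell^{10}$ in (ii).

\subsection{A reversible strain}
Let $T_0=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Suppose that a period contains $k\le\ell$ \emph{forward} slots, of length $\tau$, in which the outer matrix $B(t)$ is $I$. Suppose that it also contains $k$ \emph{backward} pairs of slots, of length $\tau/\ell$ each, in which $B(t)$ is $B'$ and then $B''$, as in Lemma \ref{prof}(i). The \emph{count} is the number of completed forward slots minus the number of completed backward pairs.

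\begin{lemma}\label{unit}
Let $0<b\le M^{-1/2}$ and $\nu=\lfloor L/\ell^3\rfloor$. There are $\varpi_1,\dots,\varpi_\nu\in\mathcal P$, of norm $O(\ell^{-11})$, with the following property. Let $F_1=I$, $F_{s+1}=F_sW_s$ and $W_s(0)=I$, where $\dot W_s=S(\varpi_s,BF_s)W_s$ in the above slots and $\dot W_s=0$ at other times. Then every $F_s$ is periodic and equals $I+O(\ell b)$. Between these slots and pairs, when the count is $i$,
$$F_{\nu+1}=I+ibT_0+O(\ell^3b^2).$$
\end{lemma}

\begin{proof}
We choose the profiles successively. For a traceless $Y$ with $|Y|\le1$, split $Y-T_0=X'+X''$ linearly, with $X'\in\mathfrak p_{B'}$ and $X''\in\mathfrak p_{B''}$. Let $\varpi_s$ have the strains
$$\frac b{\nu\tau}\,(T_0,\ \ell X',\ \ell X'')$$
at $I,B',B''$. Its norm is $O(\ell b/\nu\tau)=O(\ell^{-11})$.

By induction $F_s=I+O(\ell b)$, so replacing $B$ by $BF_s$ changes the strain by $O(\ell^2b^2/\nu\tau)$. After one period, therefore,
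$$\log W_s=\frac{kb}\nu\big(Y+O(\ell^2b)\big).$$
By Brouwer's theorem this vanishes for some $Y=O(\ell^2b)$. With that choice, $W_s=I+O(\ell b/\nu)$ at all times, and $W_s=I+ibT_0/\nu+O(\ell^3b^2/\nu)$ at count $i$. Multiplying over $s$ closes the induction and proves the lemma.
\end{proof}

We call such a family of layers a \emph{unit}, and $F_{\nu+1}$ its \emph{output}.

\subsection{Compounding the deformations}
Let $A_\sigma$ be a continuous path in $SL_2(\R)$ from $I$ to a matrix of norm $M$. Rotations on the left play no role. So, with suitable axes, we may regard the last matrix as $D=\mathrm{diag}(M^{-1},M)$.

\begin{proposition}\label{layers}
There are a periodic schedule $A(t)$ with values on the path and period $O(\ell\tau)$, an integer $n\le L/\ell^2$, profiles $\varpi_1,\dots,\varpi_{n-1}$ of norm $O(\ell^{-11})$, and continuous periodic $F_1,\dots,F_n\in SL_2(\R)$ of norm at most $L^6$, with $F_n(0)=I$, such that:
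\begin{itemize}
\item[(i)] \eqref{nest} holds up to $O(L^{-\infty})$, and $S(\varpi_s,DF_s(0))=O(L^{-\infty})$.
\item[(ii)] There is a matrix $B_*$, with $N:=\|B_*\|\in[L^4,L^5]$, such that $B=AF_n$ equals $I+o(1)$ in the first slot and $(I+o(1))B_*$ in a later one. Both slots have length $\tau$, and over the rest of the period
$$\int\big(\|B\|^2+\|BB_*^{-1}\|^2\big)\d t=o(\tau N^2).$$
\end{itemize}
\end{proposition}

\begin{proof}
\textsc{Step 1. The schedule.} Let $1$ and $2$ stand for forward slots with $A=I$ and $A=D$. Let $\bar1$ stand for a backward pair in which $A$ takes values on the path at distances $1$ and $2$ from $I$, and define $\bar2$ in the same way near $D$. One period is
$$1\,(2\,1)^k\ \bar1\,(\bar2\,\bar1)^k,$$
where $k=O(\ell/\log\ell)$ is fixed in Step 3. Put $b_1=M^{-5/4}$ and $b_2=M^{-1/2}$.

The outermost unit has $b=b_1$, uses the rotated profiles, and works in all the slots $1,\bar1$. Let $E(t)$ be its output, $E_j$ its value after $j$ forward slots, and
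$$U_j=E_jE_{j-1}^{-1}=I+b_1T_0+O(\ell^3b_1^2).$$
When its count returns to $j$, we have $E(t)E_j^{-1}=I+O(\ell^3b_1^2)$. Since $M^2\ell^3b_1^2=o(1)$, it follows that
\begin{equation}\label{back}
DE(t)E_j^{-1}D^{-1}=I+o(1).
\end{equation}

Inside it we put units number $k,k-1,\dots,1$, in this order, with $b=b_2$. Unit $j$ works only in the slot $2$ and the pair $\bar2$ during which the outer count is $j$. Write $\hat G_j(t)$ for its output and $G_j=(DE_j)^{-1}\hat G_jDE_j$. Its frames are those of Lemma \ref{unit}, multiplied on the left by $EG_k\cdots G_{j+1}(DE_j)^{-1}$. So the outer matrix it sees is
$$B_j=AEG_k\cdots G_{j+1}E_j^{-1}D^{-1}.$$
In its own slots $G_k=\dots=G_{j+1}=I$, and \eqref{back} shows that Lemma \ref{unit} applies.

Finally $F_n=EG_k\cdots G_1$. Let $V_j=D^{-1}\hat G_jD$, evaluated between the forward and the backward slots of unit $j$. The matrices $U_j$ and $V_j$ have positive entries.

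\textsc{Step 2. Proof of (i).} We must check that each layer has negligible strain outside the slots of its unit. We use Lemma \ref{prof}(ii). The size of $|z(B)|$ changes by a bounded factor when $B$ is multiplied on the left by a bounded element of $SL_2(\R)$; we denote such elements by $C$.

In the slots $2,\bar2$, the outer layers see $CD(I+O(\ell b_1))$, for which $|z|\ge\ell^{10}$. For unit $j$ there are three cases.
\begin{itemize}
\item In a slot $1$ or $\bar1$ with $G_k=\dots=G_{j+1}=I$, we have $B_j=CD^{-1}$. Then $|z|\lesssim M^{-2}$.
\item In a slot $2$ or $\bar2$ at count $i<j$, we have $B_j=CDE_iE_j^{-1}D^{-1}$. Its first column has size at least $cb_1M^2$ and its second is bounded. Then $|z|\lesssim M^{-3/4}$.
\item In the remaining slots, $B_j=C\Pi U_{j+1}D^{-1}$, where $\Pi$ is a possibly empty product of matrices $D,U_i,V_i$. Here the unfinished action of the working unit, and the factor \eqref{back}, are included in $C$. Entry by entry, the second column of $U_{j+1}D^{-1}$ is $O(M^{-3/4})$ times the first. As $\Pi$ has nonnegative entries, again $|z|\lesssim M^{-3/4}$.
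\end{itemize}
The individual layers see $B_j(I+O(\ell b_2))$, for which $|z|\le\ell^{-10}$. The second case with $i=0$ also covers the configuration $A=D$, $F_s=F_s(0)$.

\textsc{Step 3. Proof of (ii).} Let $v=b_2M^2=M^{3/2}$ and $g=b_1v=M^{1/4}$. Entry by entry,
$$U_{j+1}V_j=\big(1+O(g^{-1})\big)\begin{pmatrix}1&v\\ b_1&g\end{pmatrix}.$$
The last matrix has rank one and trace $1+g$. Since $k/g=o(1)$, a product of $i\ge1$ consecutive factors is $(1+o(1))g^{i-1}$ times that matrix, entry by entry.

Put $P_i=U_{i+1}V_i\cdots U_2V_1U_1$ and $B_*=P_k$. Then $N\approx vg^{k-1}$, and we choose $k$ so that $L^4\le N\le L^5$.

In the $(i+1)$-th slot $1$ we have $B=(I+o(1))P_i$, and in the matching pair $\bar1$ we have $B=CP_i$. For $0<i<k$, both $\|P_i\|$ and $\|P_kP_i^{-1}\|$ are $O(N/g)$. In the $(i+1)$-th slot $2$ and the matching pair $\bar2$ we have $B=CDP_i$, and
$$\|DP_i\|\approx Mg^i,\qquad\|P_kP_i^{-1}D^{-1}\|\approx Mg^{k-i-1}.$$
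These are $O(N/g)$ too. As $\|X\|=\|X^{-1}\|$ in $SL_2(\R)$, all these slots contribute $O(k\tau N^2/g^2)$ to the integral. The two pairs $\bar1$ with $i=0,k$ contribute $O(\tau N^2/\ell)$.
\end{proof}

\section{The Euler equations in a bounded convex domain}\label{s4}

\subsection{Solutions with bounded vorticity}
By a \emph{solution} of \eqref{P} we mean a field $\u=\K_\Omega\omega\in C([0,T];L^2(\Omega))$, with $\u(0)=\u_0$ and $\omega\in L^\infty(\Omega\times(0,T))$, such that
$$\partial_t\omega+\nabla\cdot(\omega\u)=\curl\f$$
in distributions. Then $\u$ is bounded in $H^1\cap L^\infty$. As $\Omega$ is simply connected, \eqref{P} holds almost everywhere, with $\partial_t\u,\nabla\pi\in L^\infty(0,T;L^2)$, and the energy equality holds. These are the (S)$_2$-weak solutions of \cite{BDT} whose vorticity is bounded.

Solutions exist for all our data. They are obtained as limits of solutions on smooth subdomains, as in \cite{T,BDT}, where the maximum principle bounds the vorticity. Extended by zero, $\u$ is a bounded divergence free $BV$ field. By Ambrosio's theorem \cite{A}, it has a measure preserving flow, and bounded solutions of the transport equation are given by integration along this flow.

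In the rest of this section we assume \eqref{H}. We compare a reference solution $\bar\u$, which we design, with any solution $\hat\u$ driven by the same force. The differences $\w=\hat\u-\bar\u$ and $\vartheta=\curl\w$ obey
\begin{equation}\label{diff}
\partial_t\vartheta+\hat\u\cdot\nabla\vartheta=-\w\cdot\nabla\bar\omega,\qquad\|\w\|_\infty\lesssim\|\vartheta\|_\infty .
\end{equation}

\subsection{A rapidly stretching solution}
The main point of the next statement is that $C_1$ does not depend on $\lambda$.

\begin{proposition}\label{mix}
There is $C_1\ge10$ with the following property. Let $\lambda\ge100$, let $L$ be large in terms of $\lambda$, and put $\Gamma=\e^{C_1L}$, $Z=\lambda^{2L}$. Let $x_0\in2B_L$ and a unit vector $e$ be given.

Then there is a solution $\bar\u$ on an interval of length $O(\ell^{-4})$, vanishing at both ends, with $\|\f\|_{W^{1,\infty}}\le\ell^{-1}$. There are also a set $\mathcal E$ and a cutoff $\phi$, both supported in $B(x_0,\e^{-10L})$, and a unit vector $e'$. Writing $X$ for the flow of $\bar\u$ across the interval and $h=e'\cdot X$, we have:
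\begin{itemize}
\item[(i)] $|\mathcal E|\ge\Gamma^{-1}$. On $\mathcal E$, $|\nabla h|\ge Z/\Gamma$ and $|e\cdot\nabla h|\ge\e^{-L}|\nabla h|$.
\item[(ii)] On the $(Z\Gamma)^{-1}$-neighborhood $\mathcal E'$ of $\mathcal E$, $|D^jX|\le(Z\Gamma)^j$ for $1\le j\le4$. Moreover $\|\phi\|_{C^6}\le\Gamma$, and $\phi=1$ within distance $\Gamma^{-1}$ of $X(\mathcal E')$.
\item[(iii)] $|\bar\u\cdot\nabla d|\le\e^{-2L}$ where $3\e^{-L}\le d\le\frac34$.
\item[(iv)] Suppose that initially $\|\vartheta\|_\infty=\delta\le\e^{-C(\lambda)L}$. Then $\|\vartheta\|_\infty\le\Gamma\delta$ throughout. The flow $\hat X$ of $\hat\u$ satisfies $|\hat X-X|\le\e^{C(\lambda)L}\delta$ on $\mathcal E'$. On $\supp\phi$, the final $\vartheta$ is the initial one composed with $\hat X^{-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
\textsc{Step 1. The innermost layer.} Apply Proposition \ref{layers} to the path of Lemma \ref{sweep}. Choose $Q\in SL_2(\R)$ such that, up to rotations on the left,
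$$Q=\mathrm{diag}(N^{1/2},N^{-1/2}),\qquad B_*Q=\mathrm{diag}(N^{-1/2},N^{1/2}).$$
Looking at the two columns, we see that for every $B$
\begin{equation}\label{mid}
\|BQ\|^2\le\big(\|B\|^2+\|BB_*^{-1}\|^2\big)/N .
\end{equation}

There is a smooth even $\varpi_*$, supported in the unit discs centered at $(0,\pm20)$, such that $F(t):=(K*\varpi_*)_2(t,0)$ is within $\frac1{100}$ of $4\sin\lambda t$ in $C^1[-10,10]$. Indeed, by Runge's theorem a primitive of $-4i\sin\lambda z$ can be approximated on $|z|\le11$ by an even rational function with poles at $\pm20i$. Its derivative is the conjugate velocity of a finite sum of real multipoles, which we mollify radially. We set
$$\varpi_n(y)=\frac1{N\tau}\big[\varpi_*(y_1,y_2/N)-\varpi_*(y_2,y_1/N)\big].$$

By the \emph{own coordinates} of a layer we mean the argument of $\varpi_s$. For the two halves of $\varpi_n$ we mean the argument of $\varpi_*$. Let $\mathcal N_s$ be the $\frac12$-neighborhood of the support in these coordinates. We claim that, if $\|B\|\le L^C$,
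\begin{equation}\label{self}
|K_B*\varpi|\lesssim\ell\,\|\varpi\|_\infty\ \text{ on $\mathcal N_s$, in own coordinates, if }\supp\varpi\subset\mathcal N_s .
\end{equation}
Indeed $|K_B(y)|\lesssim(|y\cdot o|+L^{-2C}|y|)^{-1}$ for some unit vector $o$, and the integral of this over a bounded set is $O(\ell)$. This leaves the action of one half of $\varpi_n$ on the other. There both components of the separation have size $N$. Integrating first along the long side of the source gives $O(\ell)$ again.

\textsc{Step 2. Definition of $\bar\u$.} Below, $L^C$ denotes fixed powers of $L$, and $C_*$ is a constant much larger than their exponents. Let $\sigma(t)$ move from $0$ to $\sigma_1$ and stay there for a time $\ell^{-4}+L^{-2}$. It then performs $\lceil L\rceil$ periods of the schedule, stays again at $\sigma_1$ for the same time, and returns to $0$. Each change of value is made smoothly, during an inserted interval of length $L^{-C_*}$. By Lemma \ref{sweep}, $\dot\sigma$ and $\ddot\sigma$ are $O(L^{-\infty})$. We put $A(t)=A_{\sigma(t)}$.

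Before and after the periods, $F_s=F_s(0)$. During each inserted interval that adjoins a slot, we let the $F_s$ solve \eqref{nest}. This moves them by $O(L^{C-C_*})$, and we remove the discrepancy at a constant rate during the next slot or stay. Thus \eqref{nest} holds up to $O(L^{C-C_*})$ from the first stay to the last.

Let $r_s=L^{-C_*s}$, so that $r_n=\e^{-o(L)}$. Let $R=\e^{-C_*L}$. Define $\bar\u=\K_\Omega\bar\omega$, where $\bar\omega=\dot\sigma\omega_V+\sum_{s\le n}\bar\omega_s$ and
$$\bar\omega_s\big(\Phi_{\sigma(t)}(x_0)+Rr_sAF_sy,\,t\big)=a_s(t)\varpi_s(y).$$
For $s=n$ we use $F_nQ$ in place of $F_n$. The factors $a_s$ equal $1$ during the periods. In the first stay they rise linearly from $0$: those with $s<n$ during the time $\ell^{-4}$, and then $a_n$ during the time $L^{-2}$. In the last stay they return to $0$ in the reverse order.

On $\mathcal N_s$, in own coordinates, the velocity of the particles of $\bar\u$ is
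\begin{equation}\label{rel}
\text{the planar velocity induced by }\bar\omega_s\ +\ O(L^{-10})\text{ in }C^4 .
\end{equation}
For $s=n$ this also holds, in the variable $y$, on the square $\mathcal S=[-10,10]^2$. To check \eqref{rel}, note that the motion of the frame cancels the affine part of $\dot\sigma\V$. By \eqref{nest}, it also cancels the affine part of the field of the larger layers. The nonlinear part of that field, and the field of the smaller layers, are $O(L^{C-C_*})$. The nonlinear part of $\V$, and the regular part of the Green function of $\Omega$, contribute $O(R\e^{CL})$.

The layers have total area $O(R^2)$ and $\V$ preserves heights, so (iii) holds.

\textsc{Step 3. The force.} Put $g_s=(\partial_t+\bar\u\cdot\nabla)\bar\omega_s$. By \eqref{self}, \eqref{rel} and the size of the profiles, $|g_s|\lesssim\ell^{-7}$. At scale $Rr_s$, the support and the gradient of $g_s$ are controlled by $L^C$. Hence $|\nabla K*g_s|\lesssim\ell^{-6}$.

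Near the common center of the layers, the linear part of $K*g_s$ is the gradient of a quadratic form $q_s$. Let $\chi_s$ be a cutoff at radius $\rho_s=R\sqrt{r_sr_{s+1}}$ about this center, and set $\f_s=K*g_s-\nabla(\chi_sq_s)$. Then $|\nabla\f_s|\lesssim\ell^{-6}$ everywhere, and $|\nabla\f_s|\le L^{-10}$ unless the distance to the center is between $\rho_s$ and $\rho_{s-1}$. So $\sum_s\f_s$ is $O(\ell^{-6})$ in $W^{1,\infty}$.

The remaining term $(\partial_t+\bar\u\cdot\nabla)(\dot\sigma\omega_V)$ is $O(L^{-\infty})$ in $C^1$. Adding its convolution with $K$ gives the required force.

\textsc{Step 4. The horseshoe.} We work in $\mathcal S$. In the first distinguished slot of Proposition \ref{layers}(ii), the coordinates $(y_1,y_2/N)$ are conformal to the physical ones, up to $o(1)$. The first half of $\varpi_n$ then induces the velocity $\tau^{-1}[(0,F(y_1))+o(1)]$ in $C^1$. The second half is at distance about $N$ in those coordinates, and contributes $o(\tau^{-1})$. In the second distinguished slot the roles are exchanged.

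At all other times we use $\|\nabla K*(\varpi_*\circ B^{-1})\|_\infty\lesssim\|\widehat{\varpi_*}\|_{L^1}$, which holds for every invertible $B$. It bounds the velocity gradient in $y$ by $C\|AF_nQ\|^2/(N\tau)$. By \eqref{mid} and Proposition \ref{layers}(ii), its integral over the rest of a period is $o(1)$. The same is true for the inserted intervals, and for the two intervals of length $L^{-2}$. The velocity induced by $\varpi_n$ vanishes at $0$, by evenness.

So the flow is a composition of $2\lceil L\rceil$ maps. Up to $o(1)$ in $C^1([-1,1]^2)$, they are alternately
$$(y_1,y_2)\mapsto(y_1,\,y_2+F(y_1)),\qquad(y_1,y_2)\mapsto(y_1+F(y_2),\,y_2).$$
Each of them has $C^4$ norm at most $L^C$.

Take a graph over $|y_1|\le1$, with height and slope at most $1$, and choose a sign $\pm$. There are at least $c\lambda$ complete intervals in $[-0.9,0.9]$ on which $\pm\cos\lambda y_1\ge\frac12$, with $c$ absolute. Over each of them, the first map expands by a factor between $\lambda$ and $5\lambda$, and the image contains a graph over $|y_2|\le1$ of the same kind. Iterate this, starting from horizontal segments. We obtain a set of measure at least $(c/5)^{2\lceil L\rceil}$ whose orbits follow these branches. Let $\mathcal E$ be this set in physical space, and choose $e'$ so that $h$ is an affine function of the final coordinate $y_1$.

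Pull back the covector $\d y_1$ along such an orbit. At each step its dominant component grows by a factor at least $\lambda$. At the start, the ratio of its second to its first component has modulus between $1/(5\lambda)$ and $1/\lambda$. The sign of this ratio is the sign chosen in the first step. We choose it so that the two terms of the pairing with $e$ do not have opposite signs. The passage to physical coordinates is a dilation by $Rr_n$, composed with a matrix of norm at most $L^C$. This proves (i).

By the chain rule, the $j$-th derivatives of the composition are at most $L^C(C\lambda)^{2j\lceil L\rceil}$. Take $\phi$ supported in the final position of $\mathcal S$, and equal to $1$ on that of $[-2,2]^2$. Then (ii) holds, with $C_1$ independent of $\lambda$.

\textsc{Step 5. Proof of (iv).} We argue by continuity, as long as $\|\vartheta\|_\infty\le\Gamma\delta$. Using \eqref{diff}, write $\vartheta=\vartheta_0+\vartheta_V+\sum_s\vartheta_s$. Here $\vartheta_0$ is the transported initial value. The other terms start from zero and have the sources $-\dot\sigma\w\cdot\nabla\omega_V$ and $-\w\cdot\nabla\bar\omega_s$.

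By \eqref{self} and \eqref{rel}, the particles of $\hat\u$ have speed $o(1)$ in own coordinates. So $\vartheta_s$ remains supported in $\mathcal N_s$. On $\mathcal N_s$, in own coordinates,
$$
|\w|\lesssim\ell\|\vartheta_s\|_\infty+L^C\sum_{s'\ne s}\min\Big(\frac{r_{s'}}{r_s},\frac{r_{s'}^2}{r_s^2}\Big)\|\vartheta_{s'}\|_\infty+\frac{L^C}{Rr_s}\big(\delta+\|\vartheta_V\|_\infty\big).
$$
Hence $\mathcal D=\|\vartheta_V\|_\infty+\max_sRr_s^{3/2}\|\vartheta_s\|_\infty$ satisfies $\mathcal D(t)\lesssim\int_0^t(\mathcal D+\delta)$. It follows that $\|\vartheta\|_\infty\le R^{-2}\delta$, which closes the argument if $C_1>2C_*$.

The bound on $\hat X-X$ is Gronwall's lemma in $\mathcal S$, where the time integral of the Lipschitz constant is at most $C(\lambda)L$. Finally, only $\vartheta_0$ is present in $\mathcal S$.
\end{proof}

\subsection{Amplification of a difference}
Put $C_0=200C_1$. The large constant $K_0$ is fixed at the end of the next proof.

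\begin{definition}\label{state}
A function $\vartheta$ on $\Omega$ is an \emph{$L$-state} if
\begin{itemize}
\item[(a)] $\|\vartheta\|_\infty=\e^{-K_0L}$;
\item[(b)] $\vartheta=0$ where $\frac14\e^{-L}\le d\le\frac12-\frac1L$;
\item[(c)] for some smooth $\varphi\ne0$, supported in $\{\e^{-2L}\le d\le\frac14\e^{-L}\}$,
$$\Big|\int\vartheta\,\Delta\varphi\Big|\ge\e^{-C_0L}\|\vartheta\|_\infty\|\varphi\|_{C^6}.$$
\end{itemize}
\end{definition}

For large $L$, a suitable multiple of the Laplacian of a bump at height $\e^{-3L/2}$ is an $L$-state.

\begin{proposition}\label{amp}
Let $L$ be large. Suppose that at some time $\bar\u=0$ and $\curl\hat\u$ is an $L$-state. Then both solutions can be continued for a time $O(\ell^{-4})$, under a common force with $\|\f\|_{W^{1,\infty}}\le\ell^{-1}$, so that at the end $\bar\u=0$ and $\curl\hat\u$ is an $L'$-state, where
$$\tfrac34L\le L'\le(1-K_0^{-1})L .$$
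\end{proposition}

\begin{proof}
Let $\delta=\e^{-K_0L}$. The constants are chosen in the order $C_0,C_2,\lambda,K_0$. We shall have $\|\vartheta\|_\infty\le\e^{C(\lambda)L}\delta$ throughout. So, for $K_0$ large, all terms that are quadratic in the difference are negligible.

In Steps 1 and 2 we use a \emph{pulse} $\bar\u=a(t)\nabla^\perp\chi$. Here $\chi\in C_c^\infty(\Omega)$, and $a$ is a tent function with integral $\eta$ and duration $\eta^{1/3}$. The corresponding force is $\partial_t\bar\u+(\bar\u\cdot\nabla)\bar\u$. It is $O(\eta^{1/3})$ in $W^{1,\infty}$, provided that $\|\chi\|_{C^2}$ and $\|\nabla\chi\|_\infty\|D^3\chi\|_\infty$ are $O(1)$.

\textsc{Step 1. Making the difference visible in $B_L$.} We show that after a first pulse
\begin{equation}\label{vis}
\sup_{B_L}|\w|\ge\e^{-C_2L}\delta ,
\end{equation}
with $C_2$ depending only on $\Omega$ and $C_0$.

Let $G=\Delta^{-1}\mu$, with $\mu\in C_c^\infty(B_L)$ of mean zero. Then $|\int\vartheta G|\le\|\mu\|_{L^1}\sup_{B_L}|\w|$. Test the equation for $\w$ with $\nabla^\perp G$. In complex notation, during a pulse,
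\begin{equation}\label{bil}
\frac{\d}{\d t}\int\vartheta G=-8a(t)\,\mathrm{Re}\int\w\,G_{zz}\,\chi_{\bar z}+\int\vartheta\,\w\cdot\nabla G .
\end{equation}

At any point $x_1\in\supp\varphi$, we can give $G_{zz}$ an arbitrary value of modulus $1$, with $\|\mu\|_\infty\le\e^{CL}$. To see this, use a conformal coordinate $\zeta$ in the unit disc which vanishes at the center of $B_L$. The coordinate $\zeta_1$ of $x_1$ satisfies $c\le|\zeta_1|\le1-\e^{-CL}$. Let $\mu$ range over the radially mollified dipoles and quadrupoles at $\zeta=0$. Outside $B_L$, the function $\zeta G_\zeta$ then ranges over all Laurent polynomials of degree at most $2$ which are real, with mean zero, on the circle. With $p=(\zeta-\zeta_1)(\zeta^{-1}-\bar\zeta_1)$, take
$$\zeta G_\zeta=(\alpha\zeta+\bar\alpha\zeta^{-1})\,p-\beta p^2 ,$$
where $\beta\in\R$ makes the mean vanish. This function is zero at $\zeta_1$. Since $|\zeta_1|\neq1$, its derivative there takes every complex value as $\alpha$ varies. This proves the assertion.

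Choose $G^1,G^2$ with $G^1_{zz}(x_1)=1$ and $G^2_{zz}(x_1)=i$. By a partition of unity, which costs a factor $\e^{CL}$ in (c), we may assume that $\varphi$ is supported so close to $x_1$ that these two functions stay uniformly independent over $\R$. Solve $\sum_jG^j_{zz}\chi_j=i\varphi_{zz}$ for real $\chi_1,\chi_2$. As $\w_z=i\vartheta/2$,
$$8\sum_j\mathrm{Re}\int\w\,G^j_{zz}(\chi_j)_{\bar z}=\int\vartheta\,\Delta\varphi .$$
Hence there are $j$ and a multiple $\chi$ of $\chi_j$, with $\|\chi\|_{C^4}\le1$, for which the coefficient of $a(t)$ in \eqref{bil} initially has modulus at least $\e^{-CL}\delta$.

During this pulse $\|\vartheta\|_\infty\le2\delta$ by \eqref{diff}, and $\w$ changes by $O(\eta\delta+\delta^2)$ in $L^2$. Take $\eta=\e^{-C'L}$ with $C'$ large. Choose the sign of $\chi$ so that the increment of $\int\vartheta G^j$ does not oppose its initial value. This gives \eqref{vis}. Note that $\vartheta$ still vanishes on $3B_L$.

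Let $x_0$ maximize $\mathrm{dist}(x,\partial(2B_L))^{C_2}|\w(x)|$ on $2B_L$. Put $\w_0=\w$, $\mathsf w=|\w_0(x_0)|$ and $e=\w_0(x_0)/\mathsf w$. By \eqref{vis} and the bound $|\w_0|\lesssim\delta$, we have $\mathsf w\gtrsim\e^{-C_2L}\delta$, and $|\w_0|\lesssim\mathsf w$ on $B(x_0,\e^{-4L})$. Since $\w_0$ is harmonic there,
\begin{equation}\label{const}
|\w_0-\mathsf we|\le\e^{-2L}\mathsf w\quad\text{on }B(x_0,\e^{-9L}).
\end{equation}

\textsc{Step 2. Recording it on a fine pattern.} Apply Proposition \ref{mix} to $x_0$ and $e$, with $\lambda\geq 100$ so large that $Z\ge\e^{C_2L}$. Let $0\le b\le1$ equal $1$ on $\mathcal E$, vanish outside the $(Z\Gamma^5)^{-1}$-neighborhood of $\mathcal E$, and satisfy $|D^jb|\lesssim(Z\Gamma^5)^j$. By (i), (ii) and \eqref{const}, on $\supp b$
$$|\nabla h|\gtrsim Z\Gamma^{-1},\qquad|\w_0\cdot\nabla h|\gtrsim\mathsf wZ\Gamma^{-2}.$$
We apply a second pulse, with
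$$\xi=\Gamma^{20},\qquad\eta=\Gamma^{-10},\qquad\chi=\mathrm{sign}(\w_0\cdot\nabla h)\,\frac{b^2\sin\xi h}{(\xi Z\Gamma)^2}.$$
Then $|D^j\chi|\lesssim(\xi Z\Gamma)^{j-2}$ for $j\le4$, and
\begin{equation}\label{lead}
-\w_0\cdot\nabla\Delta\chi=\xi b^2\,\frac{|\w_0\cdot\nabla h|\,|\nabla h|^2}{(Z\Gamma)^2}\cos\xi h+O(\mathsf wZ\Gamma^5).
\end{equation}

As long as $|\w|\lesssim\mathsf w$ near $x_0$, \eqref{diff} gives $|\vartheta|\lesssim\eta\,\mathsf w\,\xi Z\Gamma$ there. The change of $\vartheta$ is minus the divergence of $\int(\bar\omega\w+\vartheta\bar\u+\vartheta\w)\,\d t$. Apart from the quadratic term, this field is $O(\eta\mathsf w)$ and is supported in $\supp\chi$. Split the Biot--Savart kernel at distance $\e^{-C(\lambda)L}$, and integrate by parts in the far piece. We get $|\w-\w_0|\lesssim L\eta\mathsf w$ near $x_0$, so the bound on $\w$ persists.

During the pulse, the particles near $x_0$ move by $O(\eta/\xi Z\Gamma)$. Integrating \eqref{diff} along them, we find that at its end, near $x_0$,
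$$\vartheta=-\eta\,\w_0\cdot\nabla\Delta\chi+O(L\eta^2\mathsf w\,\xi Z\Gamma).$$
This part of $\vartheta$ is supported in $\mathcal E'$. Multiply by $\cos\xi h$ and use \eqref{lead}. One integration by parts gives $\int b^2\cos2\xi h=O(\Gamma^6/\xi)$, whereas $\int b^2\ge\Gamma^{-1}$. Therefore
\begin{equation}\label{pattern}
\int_{\mathcal E'}\vartheta\cos\xi h\gtrsim\eta\,\mathsf w\,\xi Z\Gamma^{-7}=\mathsf wZ\Gamma^3,\qquad\|\vartheta\|_\infty\lesssim\mathsf wZ\Gamma^{11}.
\end{equation}
Outside $\mathcal E'$ we still have $|\vartheta|\le2\delta\lesssim\mathsf wZ$.

\textsc{Step 3. Unfolding the pattern.} Now run the solution of Proposition \ref{mix}, and set $\varphi'(x)=-\xi^{-2}\phi(x)\cos(\xi e'\cdot x)$. Then $\Delta\varphi'$ is bounded, $\|\varphi'\|_{C^6}\lesssim\Gamma^{81}$, and $(\Delta\varphi')\circ X=\cos\xi h$ on $\mathcal E'$. By (iv) and \eqref{pattern}, at the final time
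$$\mathsf wZ\Gamma^3\lesssim\int\vartheta\,\Delta\varphi'\lesssim\|\vartheta\|_\infty\lesssim\mathsf wZ\Gamma^{12}.$$
So $\e^L\delta\le\|\vartheta\|_\infty\le\e^{C(\lambda)L}\delta$. Define $L'$ by $\|\vartheta\|_\infty=\e^{-K_0L'}$. For $K_0$ large, $L'$ lies in the stated range.

The function $\varphi'$ is supported at heights close to $\e^{-L}$, and $\int\vartheta\Delta\varphi'\gtrsim\Gamma^{-90}\|\vartheta\|_\infty\|\varphi'\|_{C^6}$. This gives (c) for $L'$. For (b), note that the source in \eqref{diff} always vanishes on $\{3\e^{-L}\le d<\frac34\}$. In that region the heights of particles change by at most $2\e^{-2L}$, by (iii). So $\vartheta$ still vanishes on $\{\frac14\e^{-L'}\le d\le\frac12-\frac1{L'}\}$.
\end{proof}

\section{Main Results}\label{s5}

We begin with the extension of the uniqueness theorem of \cite{BDT}.

\begin{theorem}\label{thmU}
There is a constant $C_\Omega$ such that the following holds. Let $\Omega$ be a bounded convex domain with
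\begin{equation}\label{osg}
\int_0^{1/2}\frac{\e^{-C_\Omega m(r)}}{r\log\frac1r}\,\d r=\infty .
\end{equation}
This is the case if $m(r)\le C_\Omega^{-1}\log\log\log\frac1r+O(1)$. Then, for every $T>0$, every $\u_0\in\K_\Omega L^\infty(\Omega)$ and every $\f\in L^\infty(0,T;W^{1,\infty}(\Omega))$, Problem \eqref{P} has exactly one solution with bounded vorticity.
\end{theorem}

\begin{proof}
By \eqref{calJ} and the monotonicity of $m$, condition \eqref{osg} with $C_\Omega$ large implies
\begin{equation}\label{sum}
\sum_n\J(2^n)^{-5}=\infty .
\end{equation}
It also excludes atoms of $\kappa^\circ$, so that $\J(L)=\e^{o(L)}$ by \eqref{J0}.

Let $\u^1,\u^2$ be two solutions. Put $\w=\u^2-\u^1$, $\vartheta=\curl\w$ and $y(t)=\|\w(t)\|_{L^2}$. Let $\v$ be the field that Proposition \ref{flow} associates with $\omega^1$. Transport a test function $\varphi(t)\in C_c^\infty(\Omega_L)$ backward in time by $\v$. Then
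$$\frac{\d}{\d s}\int\vartheta\varphi=\int\big(\vartheta(\u^1-\v)+\omega^2\w\big)\cdot\nabla\varphi ,$$
and $\|\nabla\varphi(s)\|_{L^2}\lesssim\J^3\e^{CL\J^5(t-s)}\|\nabla\varphi(t)\|_{L^2}$. Take the supremum over $\|\nabla\varphi(t)\|_{L^2}\le1$ and use \eqref{sub}. For $t\ge t_0$ we obtain
$$
y(t)\lesssim\e^{-c_0L}+\J^3\e^{CL\J^5(t-t_0)}y(t_0)+\J^3\int_{t_0}^t\e^{CL\J^5(t-s)}\big(y(s)+\e^{-c_0L}\big)\d s .
$$
By Gronwall's lemma, there is $c>0$ such that, for all large $L$,
$$y(t_0)\le\e^{-c_0L}\ \Longrightarrow\ y(t)\le\e^{-c_0L/2}\quad\text{for }0\le t-t_0\le c\,\J(L)^{-5}.$$
Since $y(0)=0$, we may apply this successively with $L=2^n,2^{n-1},\dots,2^{n_0}$. By \eqref{sum}, the time intervals cover $[0,T]$ when $n$ is large. Thus $y\le\exp(-c_02^{n_0-1})$ on $[0,T]$. Letting $n_0\to\infty$ gives $y=0$.
\end{proof}

The second theorem shows that the triple logarithm cannot be improved.

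\begin{theorem}\label{thmN}
Let $\Omega$ be a bounded convex domain satisfying \eqref{H}. For all $T,\varepsilon>0$ there is a force with $\|\f\|_{L^\infty(0,T;W^{1,\infty})}\le\varepsilon$ for which Problem \eqref{P}, with $\u_0=0$, has two solutions $\bar\u,\hat\u$ with bounded vorticity such that
$$\bar\u(T)=0,\qquad\hat\u(T)\ne0 .$$
\end{theorem}

\begin{proof}
Fix a large $L_0$. For an integer $n>L_0$, start $\bar\u_n$ from rest and $\hat\u_n$ from an $n$-state. Apply Proposition \ref{amp} repeatedly, until the parameter first falls below $L_0$. The successive parameters decrease at least geometrically, so the time used is at most
$$C\sum_{j\ge0}\big(\log L_0+j/K_0\big)^{-4}.$$
We take $L_0$ so large that this is less than $T$, and that $1/\log L_0\le\varepsilon$.

From then on we set the force equal to zero. The first solution stays at rest and the second conserves its energy. By Definition \ref{state}(c), $\|\hat\u_n(T)\|_{L^2}\ge c>0$, with $c$ independent of $n$.

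The forces are bounded by $\varepsilon$, so the vorticities are uniformly bounded. Both sequences are therefore bounded in $L^\infty(0,T;H^1)\cap W^{1,\infty}(0,T;L^2)$. Along a subsequence they converge in $C([0,T];L^2)$, while the vorticities and the forces converge weakly-$*$. The two limits solve \eqref{P} with the same force. Both start from rest, since $\|\curl\hat\u_n(0)\|_\infty=\e^{-K_0n}$. Their values at time $T$ are as stated.
\end{proof}

\begin{corollary}\label{cor}
For small $s$, let $\mu(s)=\big(\log\frac1s\,\log\log\frac1s\big)^{-1}$.
\begin{itemize}
\item[(a)] Let the boundary of a bounded convex domain consist of finitely many $C^1$ arcs, meeting at corners of aperture at most $\pi/2$. Suppose that on each arc the unit tangent has modulus of continuity $a\mu$, with $a\le C_\Omega^{-1}$, or is Dini continuous. Then solutions with bounded vorticity are unique, for all data.
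\item[(b)] There are $a<\infty$ and a strictly convex $C^1$ domain, smooth except at one point, whose unit tangent has modulus of continuity $a\mu$, and in which the conclusion of Theorem \ref{thmN} holds.
\end{itemize}
\end{corollary}

\begin{proof}
(a) The tangent turns monotonically, so $\kappa^\circ(B(x,s))\le C_\Omega a\mu(s)$ for small $s$. Since $\int_r\mu(s)\frac{\d s}s=\log\log\log\frac1r+O(1)$, Theorem \ref{thmU} applies. In the Dini case $m$ is bounded.

(b) Modify a disc very close to one boundary point, taken as the origin, so that the boundary there is the graph of a function with derivative $a'\,\mathrm{sign}(x_1)\,\mu(|x_1|)$. This can be done for any $a'$, keeping strict convexity and a fixed lower bound on the inradius. Then $\kappa(B(0,s))=(2a'+o(1))\mu(s)$. As $\log\log\log(1/r^\sharp)=o(\log\log\log\frac1r)$, we get
$$m(0;r,r^\sharp)=(2a'+o(1))\log\log\log\tfrac1r .$$
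So \eqref{H} holds when $a'$ is large.
\end{proof}

\section{Additional remarks}\label{s6}

\subsection{Domains covered by the two theorems}
Theorem \ref{thmU} contains the rectangle of \cite{BDT}, the convex domains among those of \cite{LMW,DT}, and the convex $C^{1,\alpha}$ domains of \cite{AN2}. It also applies to some $C^1$ domains for which $\Psi'$ is unbounded.

For tangents with modulus of continuity $(\log\frac1s)^{-\theta}$, uniqueness holds in all convex domains if $\theta>1$. It fails in some of them if $\theta\le1$. Hypothesis \eqref{H} is local, and it holds in particular at any obtuse corner, whatever the rest of the convex boundary.

\subsection{Questions not settled here}
The two theorems determine the order of the critical modulus, but not a critical constant. They do not give a necessary and sufficient condition either. They leave undecided some domains whose curvature passes from one side of the threshold to the other along a sequence of scales, and those which exceed it only at points tending to $\Sigma$.

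The force in Theorem \ref{thmN} belongs to the class of \cite[Theorem 5.2]{BDT}. It is essential to our construction, since it creates and removes the layers. We do not know whether uniqueness can fail in a convex $C^1$ domain when $\f=0$.

\end{document}
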